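\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\les}{\lesssim}

\begin{document}
\title{Global Well-posedness and Blowup for Incompressible Isotropic Elastodynamics in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
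\maketitle

\begin{abstract}
We prove that two-dimensional incompressible isotropic elastodynamics, with strain energy $w(\frac12|F|^2-1)$, is globally well-posed for small data if and only if $w''(0)=0$. In that case it suffices that the velocity and the displacement gradient be small in the unweighted space $H^s$, $s>2$. Otherwise localized data of size $\ep$ have lifespan at least $\exp(c/\ep^2)$, and this order is sharp.
\end{abstract}

\section{Introduction}

The subject of this paper is the long time behavior of small motions of a homogeneous, isotropic, incompressible elastic body filling the plane. The strain energy of such a body has the form $W(F)=w(\frac12|F|^2-1)$, and the Hookean law is $w(\tau)=\tau$. We determine all $w$ for which small data give global classical solutions. For every other $w$ we find the sharp order of the lifespan.

We first recall what is known. For quasilinear wave equations in three dimensions, small solutions are global under the null condition of Klainerman \cite{Kl} and Christodoulou \cite{Ch}. Incompressible isotropic elasticity satisfies this condition automatically, and Sideris and Thomases \cite{ST} proved global existence in three dimensions. In two dimensions the cubic terms matter too, and Alinhac's theorem for scalar equations \cite{Al} needs a second null condition.

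For planar incompressible elasticity with general $w$, Lei, Sideris and Zhou \cite{LSZ} obtained the lifespan $\exp(c/\ep)$ for data of size $\ep$ in a weighted Sobolev space. Lei \cite{Lei} then proved global existence for the Hookean law, for weighted data with ten derivatives. Wang \cite{Wang} gave a second proof, Cai, Lei, Lin and Masmoudi \cite{CLLM} treated the vanishing viscosity limit, and Cai \cite{Cai} bounded the top order energy. Zhang and Zhou \cite{ZZ} used the semilinear, wave map type structure of the Hookean system to reach the critical space $\dot B^1_{2,1}$ for the velocity and the displacement gradient. All these global theorems concern the Hookean law. An extension to general isotropic materials is announced in the arXiv version of \cite{Lei} and suggested in \cite[Section 1.1]{Wang}. On the other hand, formal expansions lead to a cubically nonlinear equation for shear waves; see \cite{DGS}.

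We show that the extension holds exactly when $w''(0)=0$. It then holds without weights, in the whole classical range $s>2$, with uniform bounds and scattering. When $w''(0)\ne0$ we improve the lifespan of \cite{LSZ} to $\exp(c/\ep^2)$ and prove blowup on this time scale. We also show that the critical space theorem of \cite{ZZ} fails for every material that is not exactly Hookean near equilibrium.

Without weights there is no rate of pointwise decay, so we control the Hookean part of the nonlinearity by bilinear $L^2$ estimates. These need the solution to be close to a flat wave, and the quasilinear terms destroy this at high frequency. We therefore cut the time axis into $\la$ intervals when we work at frequency $\la$. Summing over the intervals costs one derivative in the energy estimate, and incompressibility gains exactly one. The gain is a frequency localized form of Lei's observation that the pressure is smoother than it appears.

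Frequency dependent time intervals go back to Bahouri and Chemin \cite{BC} and Tataru \cite{Ta1}, and frequency envelopes to Tao \cite{Tao}. Ifrim and Tataru \cite{IT} combined bilinear estimates with lossy Strichartz estimates for quasilinear Schr\"odinger flows. Our bilinear estimate is of the type proved by Candy \cite{Ca} and used in \cite{CH,ZZ}. We give a short direct proof, based on Alinhac's ghost weight and on the plane wave decomposition of \cite{Ta2}. The blowup proof follows the treatment of radial waves by John \cite{Jo} and H\"ormander \cite{Ho}.

Section 2 states the theorems and reduces the existence results to a priori estimates. Section 3 contains the bilinear and product estimates. Sections 4, 5 and 6 treat the pressure, the energy and the dispersive norms. Section 7 proves blowup, and Appendix A records the local theory.

\section{The Equations and the Main Results}

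Let $X(t,y)=y+Y(t,y)$ be the flow map and $F=\nabla X$, where $(\nabla Y)_{ia}=\partial_aY^i$. Write $D=(\partial_t,\partial_1,\partial_2)$ and $\Box=\partial_t^2-\Delta$. On $\{\det F=1\}$ a smooth, isotropic, frame indifferent energy equals $w(\frac12|F|^2-1)$ with $w\in C^\infty([0,\infty))$. We assume that the shear modulus $w'(0)$ is positive, and we set
\[
w(0)=0,\qquad w'(0)=1,\qquad \beta=w''(0).
\]
For a $2\times2$ matrix $G$ put
\[
\tau(G)=\tfrac12|G|^2-\det G=\tfrac12(G_{11}-G_{22})^2+\tfrac12(G_{12}+G_{21})^2,\qquad R(G)=w(\tau(G))-\tau(G).
\]
If $\det F=1$, then $\frac12|F|^2-1=\tau(F)=\tau(\nabla Y)$. Hence $W=\frac12|F|^2-1+R(\nabla Y)$, and the equations of motion are
\begin{equation}\label{eq}
\Box Y+\cof F\,\nabla p=N:=\dv R'(\nabla Y),\qquad \det F=1.
\end{equation}
The function $R$ vanishes to order $k+2$ at the origin, where
\[
k=4\ \text{ if }\beta=0,\qquad k=2\ \text{ if }\beta\ne0 .
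\]

Let $[0,\tau_*)$ be the largest interval on which $w'>0$ and $w'+2\tau w''>0$. This is the range of hyperbolicity, and $\tau_*=\infty$ for a strongly elliptic material. By a solution we mean one with $DY\in C_tH^s$ for some $s>2$, $\nabla p\in C_tL^2$ and $\tau(F)<\tau_*$. Data $(Y,\partial_tY)(0)=(Y_0,V_0)$ are \emph{admissible} if $F_0=I+\nabla Y_0$ satisfies
\[
\det F_0=1,\qquad \cof F_0:\nabla V_0=0,\qquad \tau(F_0)<\tau_*.
\]
We denote the lifespan of the solution by $T_*$; see Appendix A. Let $(r,\theta)$ be polar coordinates, let $J$ be the rotation by $\pi/2$, and put $\Omega Y=\partial_\theta Y-JY$.

\begin{thm}\label{T1}
Suppose that $\beta=0$ and $2<s\le\kappa$. There are $\ep_0,C>0$, depending only on $w,s,\kappa$, with the following property. For admissible data with $DY(0)\in H^\kappa$ and $\|DY(0)\|_{H^s}\le\ep_0$, the solution of \eqref{eq} is global and
\[
\sup_{t\ge0}\|DY(t)\|_{H^\kappa}\le C\|DY(0)\|_{H^\kappa}.
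\]
Moreover $\|D(Y-Y^+)(t)\|_{H^\kappa}\to0$ as $t\to\infty$ for some $Y^+$ with $\Box Y^+=0$ and $\dv Y^+=0$.
\end{thm}

To describe blowup, take radial functions $\alpha_0,\alpha_1\in C_c^\infty(\R^2)$, not both zero, and consider the admissible $C_c^\infty$ data
\begin{equation}\label{twist}
X(0,y)=e^{\ep\alpha_0J}y,\qquad \partial_tX(0,y)=\ep\alpha_1JX(0,y).
\end{equation}
The solution of the linear wave equation with data $(\alpha_0Jy,\alpha_1Jy)$ has the form $U(t,r)Jy/r$. Let $\cG(x)=\lim_{t\to\infty}t^{1/2}\partial_rU(t,t+x)$ be its radiation field.

\begin{thm}\label{T2}
Suppose that $\beta\ne0$ and $s>2$. There are $\ep_0,c_0>0$ such that the following holds for admissible data.
\begin{enumerate}
\item[(i)] If $\|DY(0)\|_{H^s}\le\ep\le\ep_0$, then $T_*\ge c_0\ep^{-4}$.
\item[(ii)] If $Y_0,V_0,\Omega Y_0,\Omega V_0\in H^\infty$ and $\|DY(0)\|_{H^7}+\|D\Omega Y(0)\|_{H^2}\le\ep\le\ep_0$, then $T_*\ge\exp(c_0\ep^{-2})$.
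\item[(iii)] For the data \eqref{twist},
\[
\limsup_{\ep\to0}\ep^2\log T_*\le\Big(\sup_x\big(-\tfrac32\beta\,\cG\cG'(x)\big)\Big)^{-1}<\infty .
\]
\end{enumerate}
\end{thm}

Thus small data global well-posedness holds if and only if $\beta=0$. It holds for $w=\tau+\tau^3$, for example, and fails for the exponential law $w=e^\tau-1$. The next theorem shows that, outside the Hookean case, smallness in Theorem \ref{T1} cannot be dropped or measured in the critical norm. Recall that $H^s\subset\dot B^1_{2,1}$ for $s>1$.

\begin{thm}\label{T3}
If $w''\not\equiv0$ on $[0,\tau_*)$, there are admissible $C_c^\infty$ data with $T_*<\infty$. If $w''\not\equiv0$ on every neighborhood of $0$ and $s<3/2$, then $T_*$ and $\|DY(0)\|_{H^s}$ can both be made arbitrarily small.
\end{thm}

\begin{rem}
For the Hookean law itself, \cite{ZZ} needs less regularity than Theorem \ref{T1}. We do not treat the range $3/2\le s\le2$, and we do not claim that (i) is sharp. Blowup is proved only for rotationally symmetric data.
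\end{rem}

We now introduce the notation for the proofs. For vector fields $A,B$ define the symmetric bracket
\begin{equation}\label{br}
[A,B]=\cof\nabla A:\nabla B=\dv\big((\cof\nabla A)^\top B\big)=\dv A\,\dv B-\partial_iA^j\partial_jB^i .
\end{equation}
The integral $\int\pi[A,B]\,dy$ always means $-\int(\cof\nabla A\,\nabla\pi)\cdot B\,dy$. Note that $[X,B]=\dv B+[Y,B]$ and $[X,X]=2$. Applying $\Box$ to the last identity gives $[X,\Box Y]=-\cQ(Y,Y)$, where
\[
\cQ(A,B)=[\partial_tA,\partial_tB]-[\partial_1A,\partial_1B]-[\partial_2A,\partial_2B].
\]
Let $\cA=(\cof F)^\top\cof F$. Applying $[X,\cdot\,]$ to \eqref{eq}, we obtain $p=p_H+p_R$ with
\begin{equation}\label{pr}
\dv(\cA\nabla p_H)=\cQ(Y,Y),\qquad \dv(\cA\nabla p_R)=\dv\big((\cof F)^\top N\big).
\end{equation}

Let $\PP$ be the Leray projection and $\PP^\perp=\nabla\Delta^{-1}\dv$. The letters $\la,\mu,\nu$ range over $\{1,2,4,\dots\}$, and $f_\la=P_\la f$ is the inhomogeneous Littlewood--Paley decomposition with radial symbols. Thus $f_1$ has frequencies $|\xi|\le2$, and $f_\la$ has frequencies $\la/2\le|\xi|\le2\la$ for $\la\ge2$. Fix $1<\sigma\le2\le K$. An \emph{envelope} is a sequence with $b_1=1$ and $2^{-K}\le b_{2\la}/b_\la\le2^{-\sigma}$. We shall constantly use
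\begin{equation}\label{env}
\sum_{\nu\gtrsim\la}\nu b_\nu\les\la b_\la\le1 .
\end{equation}
Put $\|f\|_{B_j}=\sup_\la\la^jb_\la^{-1}\|f_\la\|_{L^2}$.

Let $Y$ be a smooth solution on $[0,T]$, that is, $DY\in C_tH^\infty$. Fix $\ell\in\{1,3\}$ and a small $\delta>0$, and set
\[
\rho(t)=\sum_\la\la^\ell\|DY_\la(t)\|_{L^\infty},\qquad m(t)=\rho(t)^k+\|\nabla p_H(t)\|_{H^{1/2}}^2 .
\]
An interval $I\subset[0,T]$ is \emph{$\la$-short} if $\int_Im\le\delta/\la$. Let $\cY(I)=L^2(I;L^2)\cap L^\infty(I;L^2)$ and
\[
\|\Phi\|_{V^{3/2}(I)}=\sup_I\|\Phi\|_{L^2}+\sup_{t_0<\dots<t_n\text{ in }I}\Big(\sum_j\|\Phi(t_j)-\Phi(t_{j-1})\|_{L^2}^{3/2}\Big)^{2/3}.
\]
For a real vector field $Z$ put $\Phi_\la[Z]=e^{-it|\nabla|}(\partial_t+i|\nabla|)\PP Z_\la$ and
\[
\|Z\|_S=\sup_\la\ \sup_{I\ \la\text{-short}}b_\la^{-1}\Big(\|\Phi_\la[Z]\|_{V^{3/2}(I)}+\|D\PP^\perp Z_\la\|_{\cY(I)}\Big).
\]
Finally let $\cE=\|Y\|_S+\|\partial_1Y\|_S+\|\partial_2Y\|_S$. In the a priori estimates, implicit constants depend only on $w,\sigma,K$.

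\begin{prop}\label{P}
Let $\delta$ be small in terms of $w,\sigma,K$, and assume that
\begin{equation}\label{boot}
\cE\le\delta,\qquad \int_0^Tm\le\delta .
\end{equation}
Then
\begin{equation}\label{A1}
\cE\les\|DY(0)\|_{B_1},\qquad \|\nabla p_H\|_{L^2(0,T;H^{1/2})}^2\le\delta/4 .
\end{equation}
If $\ell=1$, then
\begin{equation}\label{A2}
\|\rho\|_{L^4(0,T)}\les\cE .
\end{equation}
If $\ell=3$, $b_\la=\la^{-6}$ and $Y_0,V_0,\Omega Y_0,\Omega V_0\in H^\infty$, then
\begin{equation}\label{A3}
\|\rho\|_{L^2(0,T)}\les\log^{1/2}(2+T)\big(\cE+\|D\Omega Y(0)\|_{H^2}\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1} and of Theorem \ref{T2}(i), (ii)]
First let the data be smooth, nonzero and of size $\ep$. For Theorem \ref{T2}(ii) take $\ell=3$, $\sigma=2$, $K=6$ and $b_\la=\la^{-6}$. In the other two cases take $\ell=1$, $1<\sigma<\min(2,s-1)$ and $K=\kappa$, with $\kappa=s$ for (i). There we use the envelope $b_\la=e_\la/e_1$, where
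\[
e_\la=\sum_\nu\min\{(\nu/\la)^\sigma,(\nu/\la)^K\}\,\nu\|DY_\nu(0)\|_{L^2}.
\]
Then $\|DY(0)\|_{B_1}\le e_1\les\ep$, and Schur's test gives $\|\la^{\kappa-1}e_\la\|_{\ell^2}\les\|DY(0)\|_{H^\kappa}$.

In all cases $\|DY(0)\|_{B_1}\les\ep$. Since the solution is smooth and $b_\la\ge\la^{-K}$, increasing $T$ by $h$ increases $\cE$ by $O(h^{1/2})$. So $\cE$ is continuous in $T$, and \eqref{boot} holds for small $T$. While it holds, Proposition \ref{P} gives $\cE\les\ep$, and in the three cases
\[
\int_0^T\rho^k\les\ep^4,\qquad \int_0^T\rho^k\les T^{1/2}\ep^2,\qquad \int_0^T\rho^k\les\ep^2\log(2+T).
\]
For small $\ep_0$ and $c_0$ this improves \eqref{boot} on the stated time intervals. The solution therefore exists on them. When $\ell=1$ we also obtain
\begin{equation}\label{fin}
\la\|DY_\la(t)\|_{L^2}\les e_\la,\qquad \|\Phi_\la[Y]\|_{V^{3/2}([0,T])}\les\la,\qquad \|D\PP^\perp Y\|_{L^2(0,T;L^2)}\les1,
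\end{equation}
because $[0,T]$ is a union of $\la$ intervals that are $\la$-short. The first bound gives the $H^\kappa$ estimate. By the approximation in Appendix A, these conclusions extend to $H^\kappa$ data.

For scattering, let $T=\infty$. By \eqref{fin}, each $\Phi_\la[Y](t)$ has a limit in $L^2$. The function $D\PP^\perp Y$ is square integrable and Lipschitz in $t$ with values in $L^2$, so it tends to zero. The first bound in \eqref{fin} upgrades both limits to $H^\kappa$.
\end{proof}

Sections 3--6 prove Proposition \ref{P}, and \eqref{boot} is assumed there.

\section{Preliminaries}

A \emph{free wave} is a function $e^{\pm it|\nabla|}f_0$. For $n=2,3$, an $n$-atom on $I$ is a finite sum $\sum_j1_{I_j}(t)v_j$. Here the $I_j\subset I$ are disjoint intervals, the $v_j$ are \emph{divergence free} free waves, and $\sum_j\|v_j(0)\|_{L^2}^n\le1$. Let $U^n(I)$ be the space of $\ell^1$ combinations of $n$-atoms. Then $U^2\subset U^3\subset L^\infty L^2$. We use the embedding of Koch and Tataru (see \cite[Corollary 2.6]{HHK}): if $\Phi:I\to L^2$ is continuous and divergence free, then
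\begin{equation}\label{emb}
\|e^{\pm it|\nabla|}\Phi\|_{U^2(I)}\les\|\Phi\|_{V^{3/2}(I)} .
\end{equation}

\begin{lem}\label{L1}
If $f$ is a scalar free wave with frequencies $|\xi|\les\mu$, then
\[
\|v\cdot\nabla f\|_{L^2(I\times\R^2)}\les\mu^{1/2}\|\nabla f(0)\|_{L^2}\|v\|_{U^3(I)} .
\]
\end{lem}

\begin{proof}
By conjugation, homogeneous dyadic decomposition and scaling, we may assume that $\mu=1$ and $f=e^{it|\nabla|}\chi(|\nabla|)f_0$, where $\chi\in C_c^\infty((0,\infty))$ is real and $\|f_0\|_{L^2}=1$.

\emph{One free wave.} Let $v=\nabla^\perp\psi$ be a free wave. Let $\phi(y)$ be Lipschitz with $|\nabla\phi|=1$ a.e., and let $0\le a\in L^1(\R)$ have primitive $\tilde a$. The ghost weight identity reads
\[
\frac d{dt}\int\tilde a(t-\phi)|D\psi|^2dy=\int a(t-\phi)|\nabla\psi+\partial_t\psi\nabla\phi|^2dy .
\]
Since $|v\cdot\nabla\phi|\le|\nabla\psi+\partial_t\psi\nabla\phi|$, it gives
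\begin{equation}\label{ghost}
\iint a(t-\phi)|v\cdot\nabla\phi|^2dy\,dt\les\|a\|_{L^1}\|v(0)\|_{L^2}^2 .
\end{equation}
Polar coordinates in frequency give $\nabla f=\int_{\mathbb S^1}\omega f_\omega(t+y\cdot\omega)\,d\omega$ with $\int\|f_\omega\|_{L^2(\R)}^2d\omega\les1$. Apply \eqref{ghost} with $\phi=-y\cdot\omega$ and $a=|f_\omega|^2$, and integrate in $\omega$. We obtain
\begin{equation}\label{one}
\|v\cdot\nabla f\|_{L^2(\R^{1+2})}\les\|v(0)\|_{L^2}.
\end{equation}

\emph{Several free waves.} Let $I_1,\dots,I_n$ be disjoint intervals, and let $v_j$ be divergence free free waves with $\|v_j(0)\|_{L^2}\le1$. Put $T_jf_0=1_{I_j}v_j\cdot\nabla f$. The kernel of $T_iT_j^*$ is
\[
-1_{I_i}(t)1_{I_j}(t')\,v_i^a(t,y)\overline{v_j^b(t',y')}\,\partial_a\partial_b\mathsf K(t-t',y-y'),
\]
where $\mathsf K(t,\cdot)$ is the radial kernel of $e^{it|\nabla|}\chi(|\nabla|)^2$. By stationary phase, $\mathsf K$ and its derivatives are $O(\langle t\rangle^{-1/2}\langle|t|-r\rangle^{-2})$. Moreover
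\[
\nabla^2\mathsf K=(\mathsf K_{rr}-\mathsf K_r/r)\,\frac{y\otimes y}{r^2}+(\mathsf K_r/r)I,\qquad |\mathsf K_r/r|\les\langle t\rangle^{-3/2}.
\]
For the last bound use $|\mathsf K_r/r|\le|\nabla^2\mathsf K|$ when $r\le\langle t\rangle/2$.

Let $d$ be the distance from $I_i$ to $I_j$. We estimate the square of the Hilbert--Schmidt norm of $T_iT_j^*$. For the first term of $\nabla^2\mathsf K$, integrate in $(t,y)$ by \eqref{ghost} with $\phi=\pm|y-y'|$ and $a=\langle\cdot-t'\rangle^{-4}$, and then integrate in $(t',y')$. The result is $O(|I_j|/\langle d\rangle)$. The second term contributes at most $C\int_{I_j}\int_{I_i}\langle t-t'\rangle^{-3}\les|I_j|/\langle d\rangle$. With \eqref{one} this gives
\[
\|T_iT_j^*\|^2\les\min\{1,|I_j|/d\}.
\]
Fix $j$ and consider the other intervals with $|I_i|\ge|I_j|$. The $l$-th of these on either side of $I_j$ has $d\ge(l-1)|I_j|$. By symmetry in $i,j$ it follows that $\sum_{i,j}\|T_iT_j^*\|^2\les n\log2n$. The norm of the matrix $(T_iT_j^*)$ is at most the square root of this sum. Therefore
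\[
\Big(\sum_j\|T_jf_0\|_{L^2}^2\Big)^{1/2}\les(n\log2n)^{1/4}.
\]

\emph{Atoms.} A $3$-atom has $O(2^{3l})$ pieces with $\|v_j(0)\|_{L^2}\sim2^{-l}$. Since $\sum_{l\ge0}2^{-l}(2^{3l}(l+1))^{1/4}$ converges, the lemma follows.
\end{proof}

Put $\cX(I)=U^2(I)+\cY(I)$. Spatial translations and bounded scalar Fourier multipliers act boundedly on all these spaces.

\begin{lem}\label{L2}
If $A$ has frequencies $|\xi|\les\mu$ and $\vartheta\in\{0,\frac12\}$, then
\[
\|\nabla\Delta^{-1}[A,B]\|_{(L^2\cap L^\infty)(I;H^{-\vartheta})}\les\mu^{1-\vartheta}\|\nabla A\|_{\cX(I)}\|B\|_{U^3(I)+\cY(I)} .
\]
\end{lem}

\begin{proof}
We have $\nabla\Delta^{-1}[A,B]=\PP^\perp((\cof\nabla A)^\top B)$. By Bernstein's inequality and $L^{4/3}\subset H^{-1/2}$, its $H^{-\vartheta}$ norm at a fixed time is $O(\mu^{1-\vartheta}\|\nabla A\|_{L^2}\|B\|_{L^2})$. This proves the $L^\infty$ bound. Now split $|\nabla|A$ and $B$ into their atomic and $\cY$ parts, keeping the frequency localization of $A$. The fixed time estimate also gives the $L^2$ bound when one factor lies in $\cY$. In the remaining case both fields are divergence free. Then $[A,B]=-\dv(B\cdot\nabla A)$ by \eqref{br}, and we apply Lemma \ref{L1} on each interval of a $2$-atom for $|\nabla|A$.
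\end{proof}

Define
\[
\|f\|_{\cX_j}=\sup_\la\ \sup_{I\ \la\text{-short}}\la^jb_\la^{-1}\|f_\la\|_{\cX(I)},
\]
and define $\cY_j$ in the same way. Then $\cY_j\subset\cX_j\subset L^\infty B_j$. By \eqref{emb},
\begin{equation}\label{SX}
\|DZ\|_{\cX_0}\les\|Z\|_S,\qquad \|DY\|_{\cX_1}\les\cE\le\delta .
\end{equation}
Joining $n$ intervals costs a factor $O(n^{1/2})$ in $\cY$. The same is true in $U^2$, because a sum of $2$-atoms on $n$ disjoint intervals is $n^{1/2}$ times an atom. For $\nu\ge\la$, a $\la$-short interval $I$ is a union of $\nu/\la$ intervals that are $\nu$-short. Hence for all $\nu$,
\begin{equation}\label{loss}
\|f_\nu\|_{\cX(I)}\les(1+\nu/\la)^{1/2}\nu^{-j}b_\nu\|f\|_{\cX_j},
\end{equation}
and likewise for $\cY$. Since $[0,T]$ is $1$-short, \eqref{env} gives
\begin{equation}\label{glob}
\|f\|_{L^2(0,T;H^{j+1/2})}\les\|f\|_{\cY_j}.
\end{equation}
When $\la$ is fixed we write $A^{\lo}=\sum_{\nu\le\la/16}A_\nu$ and $A^{\hi}=A-A^{\lo}$.

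\begin{lem}\label{L3}
Let $j\in\{0,1\}$. Then
\begin{equation}\label{null}
\|\nabla\Delta^{-1}[A,B]\|_{\cY_j}\les\|\nabla A\|_{\cX_0}\|B\|_{\cX_j}.
\end{equation}
If $I$ is $\la$-short, $v$ has the frequency support of $P_\la$, and $\|v\|_{U^3(I)+\cY(I)}\le1$, then
\begin{align}
\Big|\int_I\!\int\pi[A^{\lo},v]\Big|&\les\la^{-j}b_\la\|\nabla\pi\|_{\cY_j}\|\nabla A\|_{\cX_0},\label{lo}\\
\Big|\int_I\!\int\pi[A^{\hi},v]\Big|&\les\la^{1/2-j}b_\la\|\nabla\pi\|_{L^2(I;H^{1/2})}\|\nabla A\|_{\cX_j}.\label{hi}
\end{align}
\end{lem}

\begin{proof}
For \eqref{null}, normalize both norms to $1$. We estimate $P_\la\nabla\Delta^{-1}[A_\mu,B_\nu]$ on a $\la$-short interval by \eqref{loss} and Lemma \ref{L2} with $\vartheta=0$.
\begin{itemize}
\item If $\mu\ll\nu\sim\la$, the bound is $\mu b_\mu\la^{-j}b_\la$.
\item If $\nu\ll\mu\sim\la$, we exchange the factors and get $\nu^{2-j}b_\nu\la^{-1}b_\la\les\nu b_\nu\la^{-j}b_\la$.
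\item If $\mu\sim\nu\gtrsim\la$, the bound is $(\nu/\la)\nu^{1-j}b_\nu^2\les\la^{-1-j}(\nu b_\nu)^2$.
\end{itemize}
By \eqref{env}, each case sums to $O(\la^{-j}b_\la)$.

The bracket in \eqref{lo} has frequencies $|\xi|\sim\la$. So \eqref{lo} follows from Lemma \ref{L2} with $\vartheta=0$ and from $\sum\nu b_\nu\les1$. For \eqref{hi} take $\vartheta=\frac12$ and use
\[
\sum_{\nu\gtrsim\la}\nu^{1/2}(\nu/\la)^{1/2}\nu^{-j}b_\nu\les\la^{1/2-j}b_\la.\qedhere
\]
\end{proof}

\begin{lem}\label{L4}
With $j_+=\max(j,0)$,
\[
\|\varphi f\|_{B_j}\les\|\varphi\|_{B_{j_+}}\|f\|_{B_j}\ \ (j=-1,0,1),\qquad
\|\varphi f\|_{\cY_j}\les\|\varphi\|_{L^\infty B_j}\|f\|_{\cY_j}\ \ (j=0,1).
\]
If $\Psi$ is smooth and vanishes to order $n\ge1$ at $0$, and $\|u\|_{L^\infty}\le1$, then $\|\Psi(u)\|_{B_1}\les_\Psi\|u\|_{L^\infty}^{n-1}\|u\|_{B_1}$.
\end{lem}

\begin{proof}
Bernstein's inequality gives $\|P_\la(\varphi_\mu f_\nu)\|_{L^2}\les\min(\la,\mu,\nu)\|\varphi_\mu\|_{L^2}\|f_\nu\|_{L^2}$. In the three cases of the preceding proof we obtain
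\[
\mu b_\mu\la^{-j}b_\la,\qquad \nu^{1-j}b_\nu\la^{-j_+}b_\la,\qquad \la^{-j}\nu b_\nu^2 .
\]
For $j\ge0$ the third bound includes the factor from \eqref{loss}. All three sum to $O(\la^{-j}b_\la)$.

For the last claim, write $\Psi(u)=\sum_\nu h^\nu u_\nu$ with $h^\nu=\int_0^1\Psi'(\sum_{\mu<\nu}u_\mu+au_\nu)\,da$. Then $\|\nabla^lh^\nu\|_{L^\infty}\les_l\nu^l\|u\|_{L^\infty}^{n-1}$. Hence
\[
\|P_\la\Psi(u)\|_{L^2}\les\|u\|_{L^\infty}^{n-1}\sum_\nu\min\{1,(\nu/\la)^{K+2}\}\|u_\nu\|_{L^2},
\]
and the claim follows from the definition of an envelope.
\end{proof}

\section{Estimate of the Pressure}

Put $g=R''(\nabla Y)$. The system is invariant under translations and rotations. Thus $(Z,q)=(\partial_aY,\partial_ap)$, $a=1,2$, and $(Z,q)=(\Omega Y,\partial_\theta p)$ solve
\begin{equation}\label{lin}
\Box Z+\cof F\,\nabla q+\cof\nabla Z\,\nabla p=\dv(g\nabla Z),\qquad [X,Z]=0 .
\end{equation}
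Let $\dot\cA=(\cof\nabla Z)^\top\cof F+(\cof F)^\top\cof\nabla Z$. Differentiating \eqref{pr} gives $q=q_H+q_R$ with
\begin{align}
\dv(\cA\nabla q_H)&=2\cQ(Y,Z)-\dv(\dot\cA\nabla p_H),\label{qH}\\
\dv(\cA\nabla q_R)&=\dv\big((\cof\nabla Z)^\top N+(\cof F)^\top\dv(g\nabla Z)-\dot\cA\nabla p_R\big).\label{qR}
\end{align}
These equations are linear in $(Z,q)$, so we may normalize. From now on $Z$ is one of
\begin{equation}\label{Z}
Z=\partial_aY/\cE,\qquad Z=\Omega Y/\|\Omega Y\|_S .
\end{equation}
There is nothing to prove if the denominator vanishes. The second choice is made only when $\ell=3$ and $b_\la=\la^{-2}$. In both cases
\begin{equation}\label{Zb}
\|Z\|_S\le1,\qquad \la\|P_\la(g\nabla Z^{\lo})(t)\|_{L^2}\les m(t)b_\la .
\end{equation}
Indeed, only the pieces $g_\nu$ with $\nu\sim\la$ contribute. In the first case use $\|g\|_{B_1}\les\rho^{k-1}\cE$, which follows from Lemma \ref{L4}, and $\|\nabla Z\|_{L^\infty}\les\rho/\cE$. In the second use $\|g_\nu\|_{L^\infty}\les\nu^{-3}\|g\|_{W^{3,\infty}}\les\nu^{-3}\rho^k$ and $\|\nabla Z\|_{L^2}\les1$.

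\begin{lem}\label{L5}
We have
\begin{align}
\|\nabla p_H\|_{\cY_1}+\|D\PP^\perp Y\|_{\cY_1}&\les\delta\cE,\label{p1}\\
\|N(t)\|_{B_0}+\|\nabla p_R(t)\|_{B_0}&\les\min\{1,m(t)\}\,\cE,\label{p2}\\
\|\nabla q_H\|_{\cY_0}+\|\nabla\partial_tp_H\|_{\cY_0}+\|D\PP^\perp Z\|_{\cY_0}&\les\delta,\label{p3}\\
\|\dv(g\nabla Z)(t)\|_{B_{-1}}+\|\nabla q_R(t)\|_{B_{-1}}&\les m(t).\label{p4}
\end{align}
\end{lem}

\begin{proof}
The equation $\dv(\cA\nabla\pi)=f$ is equivalent to $\nabla\pi=\nabla\Delta^{-1}f-\PP^\perp((\cA-I)\nabla\pi)$. By \eqref{SX} and Lemma \ref{L4}, the operator $\PP^\perp(\cA-I)$ has norm $O(\delta)$ on each of $L^2$, $\cY_0$, $\cY_1$, $B_0$ and $B_{-1}$. A Neumann series gives $\|\nabla\pi\|\les\|\nabla\Delta^{-1}f\|$ in each of these spaces. Also, the constraints give
\begin{equation}\label{con}
D\PP^\perp Y=-\nabla\Delta^{-1}[Y,DY],\qquad D\PP^\perp Z=-\nabla\Delta^{-1}\big([Y,DZ]+[Z,DY]\big).
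\end{equation}
Now \eqref{p1} follows from \eqref{pr}, \eqref{SX} and \eqref{null}. Lemma \ref{L4} gives $\|R'(\nabla Y)\|_{B_1}\les\|\nabla Y\|_{L^\infty}^k\cE$, and hence \eqref{p2}.

Since $\|\dot\cA\|_{B_0}\les\|\nabla Z\|_{B_0}$, equations \eqref{qH} and \eqref{con} give in the same way
\[
\|\nabla q_H\|_{\cY_0}+\|D\PP^\perp Z\|_{\cY_0}\les\delta\|DZ\|_{\cX_0}.
\]
The function $\partial_tp_H$ solves \eqref{qH} with $\partial_tY$ in place of $Z$. To finish \eqref{p3} it is therefore enough to show that $\|D\partial_tY\|_{\cX_0}\les\delta$. For $\nabla\partial_tY$ this is \eqref{SX}. For the time derivative write
\[
\partial_t^2Y=\Delta Y-\cof F\,\nabla p_H+(N-\cof F\,\nabla p_R).
\]
The first term is covered by \eqref{SX}. The other two are $O(\delta)$ in $\cY_0$ by \eqref{p1}, \eqref{p2} and \eqref{boot}.

Finally, \eqref{Zb} and $\|g\nabla Z^{\hi}\|_{L^2}\les mb_\la$ give $\|g\nabla Z\|_{B_0}\les m$. So \eqref{p4} follows from \eqref{qR}, \eqref{p2} and Lemma \ref{L4}.
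\end{proof}

By \eqref{glob} we obtain
\begin{equation}\label{p5}
\|\nabla p_H\|_{L^2(0,T;H^{3/2})}\les\delta\cE,\qquad \|(\nabla q_H,\nabla\partial_tp_H)\|_{L^2(0,T;H^{1/2})}\les\delta .
\end{equation}
In particular the second inequality in \eqref{A1} holds.

\section{Energy Estimate}

\begin{lem}\label{L6}
For $\la\ge2$ and $0\le t\le T$,
\[
\|DZ_\la(t)\|_{L^2}^2\les\|DZ_\la(0)\|_{L^2}^2+\delta b_\la^2 .
\]
\end{lem}

\begin{proof}
Let $E=\frac12\int\big(|DZ_\la|^2+g\nabla Z_\la:\nabla Z_\la\big)dy$, which is comparable to $\|DZ_\la\|_{L^2}^2$. Put $V=\partial_tZ$ and $\mathcal C=P_\la(g\nabla Z)-g\nabla Z_\la$. By \eqref{lin}, $E'=J_1+J_2+J_3$, where
\begin{align*}
J_1&=\int\tfrac12\partial_tg\nabla Z_\la:\nabla Z_\la+\big(\dv\mathcal C-P_\la(\cof\nabla Z\,\nabla p_R)\big)\cdot V_\la,\\
J_2&=\int q\,[X,P_\la^2V],\qquad\qquad J_3=-\int P_\la(\cof\nabla Z\,\nabla p_H)\cdot V_\la .
\end{align*}
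Call a term \emph{acceptable} if its integral over every $\la$-short interval $I$ is bounded by a constant times
\[
\delta\la^{-1}b_\la^2+\la^{-1/2}b_\la^2\,\|(\nabla q_H,\nabla^2p_H,\nabla\partial_tp_H)\|_{L^2(I;H^{1/2})}.
\]
Divide $[0,t]$ into $\la$ such intervals. By the Cauchy--Schwarz inequality and \eqref{p5}, an acceptable term contributes $O(\delta b_\la^2)$ to $E(t)-E(0)$. Any term that is $O(m(t)b_\la^2)$ is acceptable.

If $L$ is $P_\la$ or $P_\la^2$, with kernel $\mathsf k$, then
\begin{equation}\label{com}
L(fh)(y)-f(y)Lh(y)=-\int_0^1\!\!\int\mathsf k(z)\,z\cdot\nabla f(y-az)\,h(y-z)\,dz\,da .
\end{equation}
The right side is a superposition, of total mass $O(\la^{-1})$, of products of translates of $\nabla f$ and $h$.

\emph{The term $J_1$.} We have $\|Dg\|_{L^\infty}\les m$. The part $Z^{\lo}$ contributes $O(mb_\la)$ to $\|\nabla\mathcal C\|_{L^2}$, by \eqref{Zb}. So does each $Z_\nu$ with $\la/16<\nu\le16\la$, by the product rule and \eqref{com}. For $\nu>16\la$ only frequencies $\sim\nu$ of $g$ occur, and the contribution is $O(\la\nu^{-1}mb_\nu)$. Thus $\|\nabla\mathcal C\|_{L^2}\les mb_\la$. By \eqref{p2} and Lemma \ref{L4}, also $\|\cof\nabla Z\,\nabla p_R\|_{B_0}\les m$. Hence $J_1=O(mb_\la^2)$.

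\emph{The term $J_2$.} Differentiating $[X,Z]=0$ in time gives $\dv V=-[Y,V]-[Z,\partial_tY]$. Therefore $[X,P_\la^2V]=\Theta+[Y^{\hi},P_\la^2V]$, where
\[
\Theta=\big([Y^{\lo},P_\la^2V]-P_\la^2[Y^{\lo},V]\big)-P_\la^2[Y^{\hi},V]-P_\la^2[Z,\partial_tY].
\]
Each of these three terms has frequencies $\la/4\le|\xi|\le4\la$. We claim that
\begin{equation}\label{gain}
\|\Theta\|_{\cY(I)}\les\delta b_\la .
\end{equation}
This is the gain of one derivative. By \eqref{com}, the first term is a superposition, of mass $O(\la^{-1})$, of brackets of translates of $\partial_aY^{\lo}$ and $V$. By \eqref{null}, the part of such a bracket at frequencies $\sim\la$ is $O(\delta\la b_\la)$ in $\cY(I)$. For the second term use \eqref{null} with $j=0$ and $\|\nabla Y^{\hi}\|_{\cX_0}\les\delta/\la$. For the third use \eqref{null} with $j=1$. This proves \eqref{gain}.

By \eqref{p3}, \eqref{p4} and \eqref{gain},
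\[
\Big|\int_I\!\int q_H\Theta\Big|\les\delta^2\la^{-1}b_\la^2,\qquad \Big|\int q_R\Theta\Big|\les\delta mb_\la^2 .
\]
The term $\int q_H[Y^{\hi},P_\la^2V]$ is acceptable by \eqref{hi} with $j=1$. Since $B_{-1}\subset L^2$,
\[
\Big|\int q_R[Y^{\hi},P_\la^2V]\Big|\les\|\nabla q_R\|_{L^2}\|\nabla Y^{\hi}\|_{L^\infty}\|V_\la\|_{L^2}\les\delta mb_\la^2 .
\]
So $J_2$ is acceptable.

\emph{The term $J_3$.} Write
\[
J_3=\int p_H[Z^{\lo},P_\la^2V]-\int\big(P_\la(\cof\nabla Z^{\hi}\,\nabla p_H)-\cof\nabla Z_\la\,\nabla p_H\big)\cdot V_\la+\int p_H[Z_\la,V_\la].
\]
The first term is acceptable by \eqref{p1} and \eqref{lo} with $j=1$. Since $P_\la Z^{\hi}=Z_\la$, formula \eqref{com} applies to the second. It is a superposition, of mass $O(\la^{-1})$, of terms $\int\partial_ap_H[Z^{\hi},V_\la]$ with $p_H$ and $Z^{\hi}$ translated. So it is acceptable by \eqref{hi} with $j=0$. By the symmetry of the bracket, the third term equals
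\[
\frac12\frac d{dt}\int p_H[Z_\la,Z_\la]-\frac12\int\partial_tp_H[Z_\la,Z_\la].
\]
As $\|Z_\la\|_{\cX(I)}\les\la^{-1}b_\la$, the last integral is acceptable by Lemma \ref{L2} with $\vartheta=\frac12$. Finally, at each time,
\[
\Big|\int p_H[Z_\la,Z_\la]\Big|\les\|\nabla p_H\|_{L^2}\|\nabla Z_\la\|_{L^2}\|Z_\la\|_{L^\infty}\les\delta^2b_\la^2.\qedhere
\]
\end{proof}

\section{Dispersive Estimates}

\begin{proof}[Proof of \eqref{A1}]
Let $I$ be $\la$-short and let $t_0<\dots<t_n$ lie in $I$. The profile $\Phi=\Phi_\la[Z]$ satisfies $\Phi'=e^{-it|\nabla|}\PP P_\la\Box Z$. By the duality of $\ell^{3/2}$ and $\ell^3$,
\[
\Big(\sum_j\|\Phi(t_j)-\Phi(t_{j-1})\|_{L^2}^{3/2}\Big)^{2/3}\les\sup_v\Big|\int_I\!\int\Box Z\cdot v\Big|,
\]
where $v$ runs over the $3$-atoms with the frequency support of $P_\la$. Since $\dv v=0$,
\[
\int\Box Z\cdot v=\int q_H[Y,v]+\int p_H[Z,v]+\int\big(\dv(g\nabla Z)-\cof\nabla Y\,\nabla q_R-\cof\nabla Z\,\nabla p_R\big)\cdot v .
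\]
By Lemmas \ref{L4} and \ref{L5}, the last integral is $O(m\la b_\la)$. As $I$ is $\la$-short, it contributes $O(\delta b_\la)$. The parts $Y^{\lo}$ and $Z^{\lo}$ contribute $O(\delta b_\la)$ by \eqref{lo}. So does $Y^{\hi}$, by \eqref{hi} and \eqref{p5}. The definition of $m$ gives $\|\nabla p_H\|_{L^2(I;H^{1/2})}\le(\delta/\la)^{1/2}$, so $Z^{\hi}$ contributes $O(\delta^{1/2}b_\la)$ by \eqref{hi}.

The $\frac32$-variation of $\Phi$ on $I$ is therefore $O(\delta^{1/2}b_\la)$. For $\la\ge2$, Lemma \ref{L6} bounds $\sup_t\|\Phi\|_{L^2}$. For $\la=1$ we bound it by the initial value plus the variation on $[0,T]$. Together with \eqref{p3}, this gives
\[
\|Z\|_S\les\|DZ(0)\|_{B_0}+\delta^{1/2}.
\]
Undoing the normalization \eqref{Z}, we find for small $\delta$ that
\begin{align}
\|\partial_aY\|_S&\les\|DY(0)\|_{B_1}+\delta^{1/2}\cE,\label{dY}\\
\|\Omega Y\|_S&\les\|D\Omega Y(0)\|_{H^2}\qquad(\ell=3,\ b_\la=\la^{-2}).\label{OY}
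\end{align}
The terms with $\la\ge2$ in $\|Y\|_S$ are bounded by $C\sum_a\|\partial_aY\|_S$. For $\la=1$ we repeat the duality argument with
\[
\int\Box Y\cdot v=\int p_H[Y,v]+\int(N-\cof\nabla Y\,\nabla p_R)\cdot v .
\]
By \eqref{hi}, \eqref{p5} and \eqref{p2}, the time integral is $O(\delta\cE)$. With \eqref{p1}, we see that $\|Y\|_S$ is also bounded by the right side of \eqref{dY}. Absorbing $\delta^{1/2}\cE$ proves \eqref{A1}.
\end{proof}

\begin{proof}[Proof of \eqref{A2} and \eqref{A3}]
By \eqref{con}, $D\PP^\perp Y=-\PP^\perp((\cof\nabla Y)^\top DY)$. The operators $\PP^\perp P_\la$, $\la\ge2$, are uniformly bounded on $L^\infty$. The usual product estimate in $B^\ell_{\infty,1}$ thus gives
\[
\sum_{\la\ge2}\la^\ell\|D\PP^\perp Y_\la\|_{L^\infty}\les\|DY\|_{L^\infty}\rho\les\delta\rho .
\]
Consequently
\begin{equation}\label{rho}
\rho\les\sum_\la\la^\ell\|D\PP Y_\la\|_{L^\infty}+\|D\PP^\perp P_1Y\|_{L^2}.
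\end{equation}
The last term is $O(\cE)$ in $(L^2\cap L^\infty)(0,T)$.

The Strichartz estimate $\|e^{\pm it|\nabla|}f_\la\|_{L^4L^\infty}\les\la^{3/4}\|f_\la\|_{L^2}$ extends to $U^2$ atom by atom. We apply it on $\la$ intervals that are $\la$-short, using \eqref{emb}, and sum the fourth powers:
\[
\|D\PP Y_\la\|_{L^4(0,T;L^\infty)}\les\la^{1/4}\la^{3/4}\la^{-1}b_\la\cE=b_\la\cE .
\]
Now \eqref{rho} and \eqref{env} give \eqref{A2}.

For \eqref{A3}, write $\|\cdot\|_*$ for the norm of $L^2(0,T;L^\infty_rL^2_\theta)$. Fang and Wang \cite[Theorem 1.2]{FW} proved that for every $a>\frac12$,
\[
\|e^{\pm it|\nabla|}f\|_*\le C_a\log^{1/2}(2+T)\|f\|_{H^a}.
\]
This also extends to $U^2$. We take $a=\frac34$. The hypothesis \eqref{boot} for the envelope $\la^{-6}$ implies it for $\la^{-2}$, so \eqref{OY} is available. Let $M$ be the right side of \eqref{A3}. Summing squares over $\la$ short intervals gives
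\[
\|D\PP Y_\la\|_*\les\la^{5/4-7}M,\qquad \|\partial_\theta D\PP Y_\la\|_*\les\la^{5/4-2}M.
\]
Here we used that $\Omega$ commutes with $\PP P_\la$. On the circle, $\|f\|_{L^\infty}^2\les\|f\|_{L^2}\|f\|_{H^1}$. Hence $\|D\PP Y_\la\|_{L^2(0,T;L^\infty)}\les\la^{-13/4}M$, and \eqref{rho} gives \eqref{A3}. The proof of Proposition \ref{P} is complete.
\end{proof}

\section{Formation of Singularities}

Consider smooth compactly supported data that commute with rotations. By uniqueness, the diffeomorphism $X(t,\cdot)$ also commutes with rotations. As it preserves area, it maps each circle $|y|=r$ to itself. Thus $X=e^{\alpha(t,r)J}y$.

Put $\gamma=r\alpha_r$ and $u=r\alpha_t$. Then $\tau(F)=\gamma^2/2$. Variations of $\alpha$ preserve the constraint, so $\alpha$ is a critical point of $\iint(\frac12u^2-w(\frac12\gamma^2))\,r\,dr\,dt$. With $f(\gamma)=\gamma w'(\gamma^2/2)$, we obtain
\[
\gamma_t=u_r-u/r,\qquad u_t=f(\gamma)_r+2f(\gamma)/r .
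\]
This is a local, strictly hyperbolic system with speeds $\pm c$, where
\begin{equation}\label{c}
c(\gamma)=\sqrt{f'(\gamma)}=1+\tfrac34\beta\gamma^2+O(\gamma^4).
\end{equation}
Set
\[
\Lambda(\gamma)=\int_0^\gamma c,\quad h=f-c\Lambda=O(\gamma^3),\quad z_\pm=\tfrac12r^{1/2}(\Lambda\mp u),\quad L_\pm=\partial_t\pm c\partial_r .
\]
A direct computation gives
\begin{equation}\label{ri}
L_\pm z_\pm=\mp\Big(\frac{3c}{2r}z_\mp+r^{-1/2}h(\gamma)\Big),\qquad \Lambda(\gamma)=r^{-1/2}(z_++z_-).
\end{equation}
Distinct integral curves of $L_+$ cannot meet before $T_*$. In both proofs below we find two that do meet.

\begin{proof}[Proof of Theorem \ref{T2}(iii)]
Let $\alpha_0,\alpha_1$ be supported in $r\le R_0$. By finite speed of propagation for \eqref{ri}, $z_\pm=0$ for $r\ge t+R_0$.

We use the following standard facts on radiation fields (\cite[Section 6.2]{Ho}, \cite{Fr}). At $r=t+x$, locally uniformly in $x$ as $t\to\infty$,
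\[
t^{1/2}U=O(1),\qquad t^{1/2}(U_r,U_t)\to(\cG(x),-\cG(x)).
\]
The function $\cG$ is smooth and vanishes for $x\ge R_0$, and $\|\cG\|_{L^2}^2$ is a positive multiple of the linear energy. So $\cG^2$ is integrable and not identically zero, and $\cG\cG'$ takes both signs. The supremum in the theorem is therefore positive.

Fix $x_1<x_2\le R_0$ with $d:=\frac34\beta(\cG(x_1)^2-\cG(x_2)^2)>0$, and fix $A>(x_2-x_1)/d$. We let first $\ep\to0$ and then $t_0\to\infty$, and $o(\cdot)$ refers to this limit. Constants in $O(\cdot)$ depend on neither parameter. Suppose that $T_*>t_1:=t_0e^{A/\ep^2}$.

On $[0,t_0]$, the local theory gives $\|DY\|_{H^3}\le C(t_0)\ep$. Then \eqref{eq} and \eqref{pr} give $\|\Box Y\|_{H^2}\le C(t_0)\ep^2$. So $Y$ differs from $\ep UJy/r$ by at most $C(t_0)\ep^2$ in $C^1_{t,y}$. Therefore
\[
z_+(t_0,t_0+x)=\ep\cG(x)+o(\ep),\qquad z_-(t_0,t_0+x)=o(\ep)\qquad(x_1\le x\le R_0).
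\]
Let $r_i(t)$ be the integral curve of $L_+$ with $r_i(t_0)=t_0+x_i$. Consider the strip
\[
\mathcal D=\{t_0\le t\le t_1,\ r_1(t)\le r\le t+R_0\}.
\]
Assume, as a continuity hypothesis, that $|z_+|+|z_-|\le(1+\max_{[x_1,R_0]}|\cG|)\ep$ in $\mathcal D$ up to some time. Then $r\sim t$ and $c=1+O(\ep^2/t)$ there. Since $\ep^2\log(t_1/t_0)=A$, we get $r-t=O(1)$.

A backward curve of $L_-$ thus reaches $r=t+R_0$ or $t=t_0$ within time $O(1)$. By \eqref{ri},
\[
z_-=O(\ep/t)+o(\ep)1_{\{t\le t_0+O(1)\}}.
\]
Backward curves of $L_+$ stay in $\mathcal D$ down to $t=t_0$. By \eqref{ri} and the last bound, $z_+$ changes by $O(\ep/t_0)$ along each of them. This improves the continuity hypothesis, so the estimates hold in all of $\mathcal D$.

In particular $\gamma(t,r_i(t))=\ep t^{-1/2}(\cG(x_i)+o(1))$. By \eqref{c}, $(r_2-r_1)'=-(d+o(1))\ep^2/t$. Hence
\[
(r_2-r_1)(t_1)=x_2-x_1-(d+o(1))A<0,
\]
which is impossible. So $\limsup\ep^2\log T_*\le(x_2-x_1)/d$. To conclude, let $x_1,x_2$ tend to any point where $\beta\cG\cG'<0$.
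\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $c'$ vanishes on $[0,\gamma_1]$, then $w'=1$ on $[0,\gamma_1^2/2]$. So there is $\gamma_0>0$ with $\gamma_0^2/2<\tau_*$ and $c'(\gamma_0)\ne0$. Under the second hypothesis, $\gamma_0$ can be taken arbitrarily small.

Any $\gamma,u\in C_c^\infty((0,\infty))$ with $\gamma^2/2<\tau_*$ define admissible $C_c^\infty$ data, through $\alpha=-\int_r^\infty\gamma(r')\,dr'/r'$. Let $\bar z_\pm$ be the local solution with data $u=0$ and $\gamma=\gamma_0\chi(r)$. Here $\chi\in C_c^\infty((0,\infty))$, $0\le\chi\le1$, and $\chi=1$ on $[1,3]$. Choose $\varphi\in C_c^\infty(\R)$ with $\varphi(0)=\operatorname{sign}c'(\gamma_0)$ and $\varphi(1)=0$. For small $a,\eta>0$ take the data
\[
z_+=\bar z_++a\,\varphi\Big(\frac{r-2}{\eta a}\Big),\qquad z_-=\bar z_- .
\]
By \eqref{ri}, the differences $\zeta_\pm=z_\pm-\bar z_\pm$ satisfy $|L_\pm\zeta_\pm|\le C(|\zeta_+|+|\zeta_-|)$ as long as they are small. We work, for $t<T_*$, in a trapezoid of determinacy with base $[1,3]$ and small height $t_2$. The constants $C,t_2$, and $c_1$ below, do not depend on $a$ or $\eta$.

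By Gronwall's inequality, $\zeta_\pm=O(a)$. Hence $\zeta_-=O(at)$, and $\zeta_+$ changes by $O(at)$ along $L_+$. Let $r_1,r_2$ be the curves of $L_+$ starting at $2$ and $2+\eta a$. For small $t_2$ and $a$, the choice of $\varphi$ gives
\[
(r_2-r_1)'\le C(r_2-r_1)-c_1a,\qquad c_1>0 .
\]
If $\eta$ is small, the curves meet by the time $2\eta/c_1<t_2$. Thus $T_*\le2\eta/c_1$.

For fixed $\eta$, the perturbation of $DY(0)$ is $O(a^{3/2})$ in $L^2$ and $O(a^{-1/2})$ in $H^2$. It therefore tends to zero in $H^s$, $s<3/2$, as $a\to0$. The unperturbed data are $O(\gamma_0)$ in $H^2$. Choosing $\gamma_0$, then $\eta$, then $a$ completes the proof.
\end{proof}

\section*{Appendix A}

\emph{Local theory.} Local well-posedness is classical; see \cite{ES}. We recall why it holds in the form used above. The function $\tau(F)$ equals $\frac12|z|^2$, where $z=(F_{11}-F_{22},F_{12}+F_{21})$. The Hessian of $w(\frac12|z|^2)$ in $z$ has eigenvalues $w'$ and $w'+2\tau w''$. So for $\tau_1<\tau_*$ and small $\eta>0$, the Hessian $H$ of
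\[
w(\tau(F))+\eta\det F=w(\tau(F))-\eta\tau(F)+\tfrac\eta2|F|^2
\]
is positive definite on $\{\tau\le\tau_1\}$. The determinant is a null Lagrangian. Hence in Eulerian variables \eqref{eq} becomes $\dv v=0$ and
\begin{gather*}
\partial_tv^i+v\cdot\nabla v^i+\partial_ip=H_{ia,jb}F_{la}\partial_lF_{jb},\\
H_{ia,jb}\big(\partial_tF_{jb}+v\cdot\nabla F_{jb}-F_{lb}\partial_lv^j\big)=0 .
\end{gather*}
This system is symmetric hyperbolic. Its symmetrizer is the identity on $v$, so the pressure drops out of all energy estimates, as for the Euler equations.

The standard energy method \cite{Ka} then gives existence, uniqueness, continuous dependence and persistence of regularity for $(v,F-I)\in H^s$, $s>2$. The solution continues as long as this norm is bounded and $\tau$ stays away from $\tau_*$. Composition with the flow of $v$ transfers these statements to $DY$. The estimate for differences, applied to a solution and its rotations, shows that $\Omega Y$ and its time derivatives stay in $H^\infty$ for the data of Theorem \ref{T2}(ii).

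\emph{Approximation.} Let admissible data have $DY(0)\in H^\kappa$, small in $H^s$. Solve
\[
G_n=\nabla\PP P_{\le n}Y_0-\nabla^2\Delta^{-1}\det G_n
\]
by contraction in $H^s$. Then $G_n$ is a gradient and $\det(I+G_n)=1$. Differentiating the equation shows that $G_n\in H^\infty$. The matrix $\nabla Y_0$ solves the same equation without $P_{\le n}$, so the usual product estimate gives $G_n\to\nabla Y_0$ in $H^\kappa$. By \eqref{br}, the constraint on the velocity is $\dv(F_0^{-1}V_0)=0$. Thus $G_n$ and $(I+G_n)P_{\le n}(F_0^{-1}V_0)$ define smooth admissible data, which converge to the given ones in $H^\kappa$.

\end{document}
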